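\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Loc}{Loc}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bu}{\mathbf{u}}

\title{Non-integrable Ising models on a cylinder: universal finite size corrections with open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The finite size correction to the pressure of the two-dimensional Ising model on a cylinder with open ends is shown to survive any sufficiently weak, even, finite-range perturbation, up to a rescaling of the aspect ratio and of the distance to the critical point. The estimate is uniform in the aspect ratio and holds throughout the critical window. In particular, the prediction of conformal field theory for an open strip holds with $c=\frac12$ for models with no exact solution.
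\end{abstract}

For a critical lattice model on a cylinder of length $M$ and circumference $N$ with open ends, conformal field theory predicts \cite{Aff,BCN,Cardy} that
\begin{equation}
\log Z\approx pMN+sN+\kappa(vM/N).\label{eq:cft}
\end{equation}
The constants $p,s,v$ depend on the model, but the function $\kappa$ should not. It should behave as $\pi c\zeta/6$ for $\zeta\to\infty$ and as $\pi c/(24\zeta)$ for $\zeta\to0$, where $c$ is the central charge. Greenblatt \cite{Gre} calculated $\kappa$ for the nearest-neighbor Ising model from the solution of McCoy and Wu \cite{MW}; see also \cite{FF,LuWu}. Exact solutions also give the near-critical scaling functions \cite{ES,HH}, and the corrections for periodic planar graphs on tori and Klein bottles \cite{KSW,Cim}.

Much less is known without an exact solution. Giuliani and Mastropietro \cite{GM} proved the $\pi c/6$ law for weakly perturbed Ising models on long tori. Boundaries were brought into the renormalization group analysis by Antinucci, Giuliani and Greenblatt \cite{AGG1,AGG2}, who obtained the scaling limit of the energy correlations on cylinders of bounded aspect ratio and named the Casimir effect as a possible further application. Later work treats boundary spin correlations \cite{CGG} and, for square-symmetric perturbations, bulk correlations in smooth domains \cite{OAI}. These results concern correlation functions. As far as I know, Equation~\eqref{eq:cft} has not been established for a non-integrable Ising model with a boundary. I prove it here, together with its extension to the critical window.

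Let $\Lambda=\{1,\dots,M\}\times\mathbb Z_N$, with $N$ even and sites $z=(x,y)$. With $\sigma_X=\prod_{z\in X}\sigma_z$, let $Z=\sum_\sigma e^{-\beta H(\sigma)}$ and
\begin{equation}
H=-\sum_eJ_e\sigma_e-\lambda\sum_{X\subset\Lambda}\bigl[U(X)+U_-(X)+U_+(X-M\hat e_1)\bigr]\sigma_X .
\end{equation}
The first sum is over nearest-neighbor edges, with $J_e=J_i>0$ for edges parallel to $\hat e_i$. The functions $U,U_\pm$ take values in $[-1,1]$ and are supported on subsets of $\mathbb Z^2$ of even cardinality and diameter at most $R$, where $R\ge1$ is an integer. The bulk interaction $U$ is translation invariant. The boundary interactions $U_\pm$ are invariant under translations in $y$, and vanish unless $X$ is within distance $R$ of the line $x=0$. No reflection or rotation symmetry is assumed.

For $\zeta>0$ and $\mu\in\mathbb R$, put $E_u=\sqrt{\mu^2+(2\pi\zeta u)^2}$ and
\begin{equation}
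\begin{split}
\kappa(\zeta,\mu)=\frac{\pi\zeta}{12}+\sum_{n\ge1}\biggl[&\log\Bigl(\cosh E_{n-1/2}+\mu\frac{\sinh E_{n-1/2}}{E_{n-1/2}}\Bigr)\\
&-\int_{n-1}^n\Bigl(E_u+\log\frac{E_u+\mu}{2E_u}\Bigr)du\biggr].
\end{split}\label{eq:kappa}
\end{equation}

\begin{theorem}\label{thm}
Fix $J_1,J_2,R$ and $\theta\in(0,1)$. There is $\lambda_0>0$ such that, for $|\lambda|\le\lambda_0$, there are numbers $\beta_c,v,\tau>0$ and functions $p(\beta),s(\beta)$, all independent of $M$ and $N$, with the following properties.

(a) For every $K$ there is $C_K$ such that, if $\ell=\min(M,N)\ge C_K$ and $|\beta-\beta_c|\le K/\ell$, then
\begin{equation}
\Bigl|\log Z-p(\beta)MN-s(\beta)N-\kappa\Bigl(\frac{vM}N,\tau(\beta_c-\beta)M\Bigr)\Bigr|\le C_K\frac{MN}{\ell^{2+\theta}}.\label{eq:main}
\end{equation}

(b) The infinite volume pressure $p_\infty$ is singular at $\beta_c$. For some constant $p'$, as $\delta\uparrow0$,
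\[
p_\infty(\beta_c+\delta)=p(\beta_c)+p'\delta+\frac{\tau^2}{4\pi v}\,\delta^2\log\frac1{|\delta|}+O(\delta^2).
\]
\end{theorem}

At the critical point the scaling function is that of the nearest-neighbor model. With $q=e^{-2\pi\zeta}$,
\begin{equation}
\kappa(\zeta,0)=\frac{\pi\zeta}{12}+\sum_{n\ge1}\log(1+q^{2n-1})=\frac16\log\frac{2\theta_3(q)^2}{\theta_2(q)\theta_4(q)}.\label{eq:theta}
\end{equation}
(The formula in \cite{Gre} has the factor $2$ in the denominator, which shifts it by a constant.) Since the bound~\eqref{eq:main} is uniform in $M/N$, either side can be sent to infinity first. At $\beta_c$ this gives
\begin{align}
\lim_{N\to\infty}\frac{\log Z}N&=pM+s+\frac{\pi}{48vM}+O(M^{-1-\theta}),\label{eq:strip}\\
\lim_{M\to\infty}\frac{\log Z}M&=pN+\frac{\pi v}{12N}+O(N^{-1-\theta}).\label{eq:cyl}
\end{align}
The product of the two amplitudes does not involve $v$, and identifies $c=\frac12$. Equation~\eqref{eq:cyl} is the type of statement obtained in \cite{GM}; the open strip and the full function $\kappa$ are the new conclusions. For $\beta\ne\beta_c$, I do not claim that $p(\beta)$ and $s(\beta)$ are exactly the thermodynamic bulk and surface terms.

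In Section~\ref{sec:grass}, I write $Z$ as a perturbed Gaussian Grassmann integral, whose action generalizes the tridiagonal matrix of \cite{MW,Gre}. Section~\ref{sec:cov} splits the covariance into pieces of finite range. Sections~\ref{sec:rg} and~\ref{sec:tune} construct the renormalization group flow and locate the critical point. Section~\ref{sec:Z} compares $Z$ with a determinant, and Section~\ref{sec:uni} expands that determinant.

Several ideas are borrowed. The irrelevance of the quartic interaction was exploited by Pinson and Spencer \cite{Spe}; see also \cite{GGM}. The gain of one dimension for boundary terms, and the vanishing of the marginal one, are due to \cite{AGG2}. Polynomial finite-range decompositions are due to Bauerschmidt \cite{Bau}, and the norms and the localization are modeled on Brydges and Slade \cite{BS}. I combine these with an elliptic estimate valid up to the boundary, which replaces the approximate image rule of \cite{AGG2}. Because the ranges are finite, all contributions that are small compared with the cylinder are \emph{exactly} linear in $MN$ and $N$, and this is what isolates the term of order one.

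Distances are measured in the sup norm, and $\nabla_i$ is the forward difference. Constants $C$ never depend on $M$, $N$, $\lambda$, $\beta$ or the scale index $j$.

\section{The Grassmann representation on a cylinder}\label{sec:grass}

Give the edge $\{z-\hat e_i,z\}$ an arbitrary weight $t_{i,z}$, with $t_{1,z}=0$ for $x=1$. The Pfaffian solution \cite{MW,Sam,AGG1} states that
\begin{equation*}
\begin{split}
\sum_\sigma\prod_e(1+t_e\sigma_e)=\pm2^{MN}\!\int\exp\sum_z\bigl[&t_{1,z}\bar\xi_{z-\hat e_1}\xi_z+t_{2,z}\bar\eta_{z-\hat e_2}\eta_z\\
&+(\bar\xi\xi+\bar\eta\eta+\bar\xi\bar\eta+\xi\bar\eta+\eta\bar\xi+\xi\eta)_z\bigr].
\end{split}
\end{equation*}
The Grassmann variables are antiperiodic in $y$, and the sign does not depend on the weights. Completing the square and integrating out $\xi_z,\eta_z$ at each site leaves the action
\begin{equation}
\mathcal A=\sum_z\bigl[\bar\xi_z\bar\eta_z+(\bar\xi_z-\bar\eta_z+t_{1,z}\bar\xi_{z-\hat e_1})(\bar\xi_z-\bar\eta_z-t_{2,z}\bar\eta_{z-\hat e_2})\bigr].\label{eq:A}
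\end{equation}

Let $\beta_0$ be Onsager's critical point, so that $t_i=\tanh\beta_0J_i$ satisfy $(1+t_1)(1+t_2)=2$. With a prime denoting the shift by $-\hat e_2$, substitute
\[
\bar\xi=(1-t_2^2)^{-1/2}(\phi_1+t_2\phi_1'),\qquad\bar\eta=(1-t_2^2)^{-1/2}(\phi_1-\phi_2).
\]
This produces a factor $\pm(1-t_2^2)^{MN}(1+t_2^N)^{-M}$. For the homogeneous weights $t_i$, the summand in Equation~\eqref{eq:A} becomes $(1-t_2^2)^{-1}$ times
\[
\phi_2\phi_1-t_2^2\phi_2'\phi_1'+t_2(\phi_1'\phi_1-\phi_2'\phi_2)+t_1(\phi_1+t_2\phi_1')_{z-\hat e_1}(\phi_2+t_2\phi_2').
\]
Summing over $y$ gives $\mathcal A=\sum_z\mathcal L_{v_0,0,0}(\phi;z)$, where $v_0=2t_2/(1-t_2^2)$ and
\begin{equation}
\begin{split}
\mathcal L_{v,w,m}(\psi;z)={}&\frac v2(\psi_{1,z}\psi_{1,z+\hat e_2}-\psi_{2,z}\psi_{2,z+\hat e_2})\\
&+\psi_{2,z}\bigl[(1+m)\psi_{1,z}-(c\psi_1)_{z-\hat e_1}\bigr].
\end{split}
\end{equation}
Fields outside $\Lambda$ are zero. From now on $c$ denotes the operator that multiplies $e^{iky}$ by
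\[
c(k)=1-\rho(1-\cos k)-iw\sin k,\qquad\rho=2t_2/(1+t_2)^2<\tfrac12 .
\]

To include the interaction, write $-\beta H=\beta_0\sum_eJ_e\sigma_e+\sum_Xu_X\sigma_X$, so that $u_X=O(|\beta-\beta_0|+|\lambda|)$. For each $X$ choose, covariantly under translations, a set of edges $\mathsf E(X)$ in its bounding rectangle with $\sigma_X=\prod_{e\in\mathsf E(X)}\sigma_e$. Since $\sigma_e(1+t_e\sigma_e)=t_e(1+\sigma_e/t_e)$, inserting $\prod_{e\in\mathsf E}\sigma_e$ in the spin sum amounts to inserting
\[
\mathcal W\Bigl(\prod_{e\in\mathsf E}\sigma_e\Bigr):=e^{\mathcal A_{\mathsf E}-\mathcal A}\prod_{e\in\mathsf E}t_e
\]
in the integral, where $\mathcal A_{\mathsf E}$ has the weights $1/t_e$ on $\mathsf E$. Regard $\mathcal W$ as a linear map on the algebra generated by independent commuting symbols $\sigma_e$ with $\sigma_e^2=1$. It factorizes over edge sets with no common vertex. In terms of its cumulants $\mathcal W^T$,
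\begin{equation}
\mathcal W\bigl(e^{\sum u_X\sigma_X}\bigr)=e^{\mathcal I},\qquad
\mathcal I=\sum_{n\ge1}\frac1{n!}\sum_{X_1,\dots,X_n}\mathcal W^T(u_{X_1}\sigma_{X_1},\dots,u_{X_n}\sigma_{X_n}).\label{eq:I}
\end{equation}

Fix any $h>0$, and use the $\ell^1$ norm on coefficients with weight $h^{\rm degree}$. Then $\|\mathcal W(\prod_{\mathsf E}\sigma_e)\|\le C^{|\mathsf E|}$. Apply Lemma~\ref{lem:cum} below, joining two sets $X_i$ when their rectangles meet. There are $n^{n-2}$ trees on $n$ vertices, so the terms of order $n$ with a given $X_1$ have total norm at most
\begin{equation}
(C\max_X|u_X|)^n.\label{eq:init}
\end{equation}
Thus the series converges for small $u_X$. Equation~\eqref{eq:I}, which holds for formal power series, then holds by analyticity.

Finally, put $\phi_z=(1+g)\psi_z$, where $g$ is a small real $2\times2$ matrix. Define the antisymmetric matrix $S$ by $\frac12\psi^{\mathsf T}S\psi=\sum_z\mathcal L_{v,w,m}(\psi;z)$. For any choice of $g,v,w,m$ and $d=(d_1,d_2)$,
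\begin{equation}
Z=\pm e^{a_0MN+a_1N}(1+t_2^N)^{-M}\int e^{\frac12\psi^{\mathsf T}S\psi+\mathcal V},\label{eq:Z}
\end{equation}
where $a_0,a_1$ depend only on $J_1,J_2,g$, and
\begin{equation}
\mathcal V=\mathcal I+\sum_z\Bigl[\mathcal L_{v_0,0,0}((1+g)\psi;z)-\mathcal L_{v,w,m}(\psi;z)+\sum_id_i\nabla_i(\psi_1\psi_2)_z\Bigr].\label{eq:V}
\end{equation}
At $x=1$ the term $-d_1(\psi_1\psi_2)_z$ is omitted, so the terms containing $d$ sum to zero. They will serve to cancel total derivatives generated by the flow.

The following bound is due, for scalar variables, to F\'eray, M\'eliot and Nikeghbali \cite{FMN}. Their argument applies unchanged.

\begin{lemma}\label{lem:cum}
Let $\mathcal G$ be a graph on $\{1,\dots,n\}$. Let moments $m_I$, $I\subset\{1,\dots,n\}$, take values in a commutative normed algebra, with $m_\emptyset=1$. Suppose that $m_I$ factorizes over the components of $\mathcal G|_I$, and that $\|m_I\|\le\prod_{i\in I}b_i$. Then the joint cumulant has norm at most $2^{n-1}\prod_ib_i$ times the number of spanning trees of $\mathcal G$.
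\end{lemma}

\begin{proof}
The cumulant is the coefficient of $s_1\cdots s_n$ in $\log\sum_Im_I\prod_{i\in I}s_i$. The sum is the partition function of a hard-core gas of connected subsets of $\mathcal G$. Its Mayer expansion writes the cumulant as a sum over partitions into connected blocks, each term being the product of the moments of the blocks times an Ursell coefficient. By Penrose's inequality \cite{Pen}, this coefficient is bounded in modulus by the number of spanning trees of the quotient graph. A partition together with such a tree can be encoded injectively by a spanning tree of $\mathcal G$ with a marked subset of its $n-1$ edges.
\end{proof}

\section{Decomposition of the matrix $S^{-1}$}\label{sec:cov}

Take $v\in[v_0/2,2v_0]$ and $4w^2\le\rho$. Then $1-2\rho\le|c(k)|\le1-k^2/C$ for $|k|\le\pi$. A Fourier transform in $y$, with $k\in\frac\pi N(2\mathbb Z+1)$, reduces $S$ to the blocks
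\begin{equation}
S(k)=\begin{bmatrix}ia&-B^*\\B&-ia\end{bmatrix},\qquad(Bu)_x=bu_x-c(k)u_{x-1},\quad u_0=0,\label{eq:Sk}
\end{equation}
where $a=v\sin k$, $b=1+m$, and $m$ is real for the moment. We have $S^*S=\operatorname{diag}(a^2+B^*B,a^2+BB^*)$, which is at least $a^2+(b-|c|)_+^2$. For small $|m|$ it follows that $\|S(k)^{-1}\|\le C/|k|$. Bounding also the finite geometric series for $B^{-1}$, we get
\begin{equation}
\|S^{-1}\|\le\min(CN,Me^{2|m|M}),\qquad\|S^{-1}\|\le1/m\ \text{ if }m>0.\label{eq:gap}
\end{equation}

Let $s_0$ bound $\|S\|$ for $m\in[-2,2]$. For odd $n$, define
\[
P_n(s_0\sin\vartheta)=\Bigl(\frac{\sin n\vartheta}{n\sin\vartheta}\Bigr)^8 .
\]
This is an even polynomial of degree less than $8n$, and $P_1=1$. On $[-s_0,s_0]$ it satisfies $0\le P_n(s)\le(s_0/ns)^8$ and $|1-P_n(s)|\le Cn|s|$. Let $L\ge145$ be an odd integer, let $\ell_j=L^j$, and set
\begin{equation}
\Gamma_j=-S^{-1}\bigl[P_{\ell_j}(iS)-P_{\ell_{j+1}}(iS)\bigr],\qquad j\ge0.
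\end{equation}
For small real $m$, the sum $\sum_j\Gamma_j=-S^{-1}$ is the covariance of the Gaussian integral in Equation~\eqref{eq:Z}. Each $\Gamma_j$ is an odd real polynomial in $S$. It is therefore antisymmetric, has range less than $8\ell_{j+1}$, and makes sense for complex $m$ and on the whole of $\mathbb Z^2$.

Extend the first component of every function or field by zero to the column $x=0$, and the second by zero to $x=M+1$. I call these the \emph{ghost columns}. Only differences $\nabla^\alpha$ whose sites lie in the extended domain of the component concerned will be used. A \emph{$j$-letter} is one of the linear forms
\[
\ell_j^{1/2+|\alpha|}\nabla^\alpha\psi_{i,z},\qquad|\alpha|\le2.
\]
A covariance $\Gamma$ has \emph{Gram constant} $\gamma$ on scale $j$ if $|\Pf[\Gamma(f_i,f_{i'})]|\le\gamma^n$ for all $j$-letters $f_1,\dots,f_n$.

\begin{lemma}\label{lem:gram}
Suppose that $4\ell_j\le\min(M,N)$, $m\in\mathbb C$ and $|m|\ell_j\le1$.

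(a) $\Gamma_j$ has Gram constant $\gamma=\gamma(L)$ on scale $j$. The same holds on $\mathbb Z^2$.

(b) If $m$ is real and $\|S^{-1}\|\le K\ell_j$, then for $i\ge j$ both $\Gamma_i$ and $\sum_{i'\ge i}\Gamma_{i'}$ have Gram constant $\gamma(L,K)L^{-(i-j)}$ on scale $i$.
\end{lemma}

\begin{proof}
Let $|u|_n$ be the $\ell^2$ norm of all the differences of order $n$ of $u$. I first show that
\begin{equation}
|u|_{n+1}\le C(|Su|_n+|m||u|_n),\qquad n\le3.\label{eq:ell}
\end{equation}
Let $f=S|_{m=0}\,u=Su-m(-u_2,u_1)$. The bound on $S(k)^{-1}$ gives $\|\nabla_2^{n+1}u\|\le C\|\nabla_2^nf\|$. For $1\le x\le M$,
\begin{align*}
u_1(x)-u_1(x-1)&=f_2(x)+iau_2(x)+(c-1)u_1(x-1),\\
u_2(x+1)-u_2(x)&=f_1(x)-iau_1(x)+(1-\bar c)u_2(x+1),
\end{align*}
and $|a|,|c-1|\le C|e^{ik}-1|$. Apply $\nabla_1^i\nabla_2^{n-i}$ to these identities. This bounds $\nabla_1^{i+1}\nabla_2^{n-i}u$, ghost columns included, in terms of $\nabla_1^i\nabla_2^{n+1-i}u$ and of $n$th differences of $f$ inside $\Lambda$. Induction on $i$ proves~\eqref{eq:ell}.

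Put $\|u\|_{\mathcal H}^2=\sum_{n\le4}\ell_j^{2n}|u|_n^2$. Iterating~\eqref{eq:ell} gives $\|u\|_{\mathcal H}\le C\sum_{n\le4}\|(\ell_jS)^nu\|$. If $\Gamma$ is an odd function of $S$, then $S^n\Gamma$ is its own transpose up to sign, so this estimate can be used on both sides:
\[
\|\Gamma\|_{\mathcal H^*\to\mathcal H}\le C\max_{n\le8}\|(\ell_jS)^n\Gamma\|.
\]
The one-dimensional Sobolev inequality, applied in each direction of a square of side $\ell_j$, gives $|F(z)|^2\le C\ell_j^{-2}\sum_{\alpha\in\{0,1\}^2}\ell_j^{2|\alpha|}\|\nabla^\alpha F\|^2$. Hence a $j$-letter has norm at most $C\ell_j^{-1/2}$ in $\mathcal H^*$. By the Gram--Hadamard inequality in $\mathcal H$ and the identity $\Pf^2=\det$, the covariance $\Gamma$ has a Gram constant on scale $j$ whose square is
\begin{equation}
C\ell_j^{-1}\max_{n\le8}\|(\ell_jS)^n\Gamma\|.\label{eq:gr}
\end{equation}

For $m\in[-2,2]$ the spectral theorem gives $\|(\ell_jS)^n\Gamma_j\|\le C\ell_j$. This matrix is a polynomial in $m$ of degree at most $C\ell_j$. By Bernstein's bound on the growth of a polynomial off an interval, passing to complex $|m|\le1/\ell_j$ costs a factor $e^{C\ell_j|m|}\le C$. This proves (a) on the cylinder. On $\mathbb Z^2$ it follows by placing the letters in the middle of a large cylinder.

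In case (b) the spectral theorem bounds~\eqref{eq:gr} by $C_K(\ell_j/\ell_i)^8$. An $i$-letter is a $j$-letter times a factor at most $(\ell_i/\ell_j)^{5/2}$, and the claim follows.
\end{proof}

\section{The renormalization map}\label{sec:rg}

For $z\in\Lambda$ and an integer $r\ge1$, let $\cB_j(z,r)\subset\mathbb Z\times\mathbb Z_N$ be the ball of radius $r\ell_j$ around $z$. A \emph{word} $\mathsf w$ is a product of an even number $|\mathsf w|$ of $j$-letters. For an even element $F$, define
\[
\|F\|_{j,h,\cB}=\inf\sum_{\mathsf w}|F_{\mathsf w}|\,h^{|\mathsf w|},
\]
where the infimum is over representations $F=\sum F_{\mathsf w}\mathsf w$ by words whose sites lie in $\cB$. This norm is submultiplicative, is additive over degrees, and decreases as $\cB$ grows. A $j$-letter is a $(j+1)$-letter times a factor at most $L^{-1/2}$. So if $F$ has no terms of degree less than $n$, and $6h'\le h\sqrt L$, then
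\begin{equation}
\|F\|_{j+1,h',\cB}\le\Bigl(\frac{6h'}{h\sqrt L}\Bigr)^n\|F\|_{j,h/6,\cB}.\label{eq:resc}
\end{equation}

A \emph{potential} on scale $j$ is a family $V(z,r)$ of even elements without constant term, with norm
\[
\|V\|_{j,h}=\sum_{r\ge1}e^r\sup_Q\sum_{z\in Q}\|V(z,r)\|_{j,h,\cB_j(z,r)}.
\]
Here $Q$ runs over squares of $\ell_j\times\ell_j$ sites, projected to the cylinder. The same norm is used for families of numbers $\varphi(z,r)$. Inside an exponential, a family stands for its sum. On $\mathbb Z^2$ I consider only translation-covariant potentials, and abbreviate $V(0,r)$ to $V(r)$.

To write $\mathcal V=\varphi_0+V_0$ in this form, assign the bracket in Equation~\eqref{eq:V} to $(z,9)$. Assign a term of order $n$ in Equation~\eqref{eq:I} to the lexicographically first site of $X_1$, with $r=10Rn$. Collect the constants in $\varphi_0$. Let
\[
\bu=(\beta,g,v,w,d)\in\mathbb R^9,\qquad\bu_0=(\beta_0,0,v_0,0,0).
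\]
By the bound~\eqref{eq:init}, for each fixed $h$ the families $\varphi_0$ and $V_0$ are analytic in $(\bu,m,\lambda)$ near $(\bu_0,0,0)$, with norms at most $C(|\bu-\bu_0|+|m|+|\lambda|)$.

Let $\E_j$ be convolution with the Gaussian Grassmann integral of covariance $\Gamma_j$. Given a potential $V$ on scale $j$, define a number $\varphi'(z,r')$ and a potential $V'=\cR_jV$ on scale $j+1$ by
\begin{equation}
\varphi'(z,r')+V'(z,r')=\sum\frac1{n!}\E_j^T\bigl(V(z_1,r_1),\dots,V(z_n,r_n)\bigr).\label{eq:step}
\end{equation}
The sum is over $n\ge1$ and all $(z_i,r_i)$ such that
\[
z_1=z,\qquad r'=8n+\Bigl\lceil\frac2L\sum_ir_i\Bigr\rceil .
\]
A cumulant vanishes unless the balls $\cB_j(z_i,r_i)$ are connected by steps shorter than $8\ell_{j+1}$. In that case $\cB_{j+1}(z,r')$ contains their $8\ell_{j+1}$-neighborhoods. In particular the sum is finite. Let $T_j$ be the linear part of $\cR_j$, given by $n=1$. Iteration defines $\varphi_j,V_j$ on the cylinder and $\varphi_j^\infty,V_j^\infty$ on $\mathbb Z^2$.

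Call a ball \emph{small} if its radius is at most $\min(M,N)/4$. The entries of $\Gamma_j$ that enter Equation~\eqref{eq:step} depend only on the restriction of $S$ to $\cB_{j+1}(z,r')$. Induction on $j$ therefore gives the following property.

\begin{quote}
\emph{Locality.} Let $\cB_j(z,r)$ be small. If it meets no ghost column, then $\varphi_j(z,r)$ and $V_j(z,r)$ equal their counterparts on $\mathbb Z^2$. If it meets the left (right) ghost column, then up to translation they depend only on $r$ and $x$ (on $r$ and $M-x$), and not on the size of the cylinder.
\end{quote}

It remains to estimate the map. Below, $C_*$ denotes absolute constants, independent of $L$ and $h$.

\begin{lemma}\label{lem:step}
Suppose that $\Gamma_j$ has Gram constant $h/6$ on scale $j$, and that $6h'\le h\sqrt L$. Then
\[
\|T_jV\|_{j+1,h'}\le C_*L(h'/h)^2\|V\|_{j,h}.
\]
There are $\varepsilon_L,C_L>0$, depending only on $L$, such that for $\|V\|_{j,h}\le\varepsilon_L$,
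\[
\|\cR_jV-T_jV\|_{j+1,h'}\le C_L\|V\|_{j,h}^2,\qquad\|\varphi'\|_{j+1}\le C_L\|V\|_{j,h},
\]
and on the cylinder $\E_je^V=e^{\varphi'+\cR_jV}$.
\end{lemma}

\begin{proof}
Expanding each letter into its fluctuating and external parts gives $\|\E_j\mathsf w\|_{j,h/6}\le(h/3)^{|\mathsf w|}$. The bound on $T_j$ now follows from~\eqref{eq:resc} with $n=2$, because a square on scale $j+1$ consists of $L^2$ squares on scale $j$ and $r'\le r+8$.

For the term of order $n$ in Equation~\eqref{eq:step}, expand each $V(z_i,r_i)$ in words $\mathsf w_i$. Apply Lemma~\ref{lem:cum} with $b_i=(h/3)^{|\mathsf w_i|}$, joining two words when their distance is less than $8\ell_{j+1}$. Fix $r_1,\dots,r_n$ and a tree rooted at $1$, and let $c_i$ be the number of children of $i$.

Given the word $\mathsf w$ of the parent of $i$, the point $z_i$ lies in a union of $C_*|\mathsf w|L^2r_i^2$ squares of side $\ell_j$. The factors $|\mathsf w|$ are absorbed by
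\[
|\mathsf w_i|^{c_i}(h/3)^{|\mathsf w_i|}\le c_i!\,h^{|\mathsf w_i|}.
\]
The sum of $\prod_ic_i!$ over trees counts labeled plane trees rooted at $1$, so it is at most $4^n(n-1)!$. Also $e^{r'}\le e^{9n}\prod_ie^{2r_i/L}$ and $r^2e^{2r/L}\le C_*e^r$. Sum from the leaves to the root, and use~\eqref{eq:resc}. The term of order $n$ then has norm at most $(C_*L^2\|V\|_{j,h})^n$. This gives the remaining bounds. The last identity follows as for Equation~\eqref{eq:I}.
\end{proof}

For $F$ on $\mathbb Z^2$, define $\Loc F$ as follows. Take the quadratic part of $F$, substitute $\psi_z\mapsto\psi_0+z\cdot\nabla\psi_0$, and drop the products of two gradients. Let $\Pi V$ be the potential whose only component, placed at $r=9$, is
\[
\sum_r\Loc V(r)=\nu\,\psi_{2,0}\psi_{1,0}+\sum_{i=1,2}\psi_0^{\mathsf T}\nu_i\nabla_i\psi_0 .
\]
Here $\nu$ is a number and $\nu_1,\nu_2$ are $2\times2$ matrices. Applied to a word in $\cB_j(0,r)$, $\Loc$ increases the norm by at most $5r$. So $\Pi$ is a projection of norm at most $C_*$ onto a nine-dimensional space. On this space
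\begin{equation}
\|\cdot\|_{j,h}\asymp h^2(\ell_j|\nu|+|\nu_1|+|\nu_2|).\label{eq:locnorm}
\end{equation}
Since $\E_j$ changes a quadratic element only by a constant,
\begin{equation}
T_j\Pi=\Pi,\qquad\Pi T_jV=\Pi V\ \text{ for quadratic }V.\label{eq:TPi}
\end{equation}

\begin{lemma}\label{lem:contr}
Suppose that $\Gamma_j$ has Gram constant $h/6$ on scale $j$.

(a) On $\mathbb Z^2$, $\|(1-\Pi)T_jV\|_{j+1,h}\le C_*L^{-1}\|V\|_{j,h}$.

(b) On a cylinder with $4\ell_{j+1}\le\min(M,N)$,
\[
\|T_jV_j\|_{j+1,h}\le C_*L^{-1}\|V_j\|_{j,h}+C_*L\|V_j^\infty\|_{j,h}.
\]
\end{lemma}

\begin{proof}
Let $F$ be the nonconstant part of $\E_jV(z,r)$, so that $\|F\|_{j,h/6}\le\|V(z,r)\|_{j,h}$. By the \emph{gain} of a word I mean the factor acquired in passing from $\|\cdot\|_{j,h/6}$ to $\|\cdot\|_{j+1,h}$. Powers of $r$ are harmless, because $r^8e^{r'}\le C_*e^{r/2}$.

(a) By Taylor's formula a $j$-letter in $\cB_j(0,r)$ equals $f^0+f^1+f^2$. Here $f^0$ is a multiple of $\psi_{1,0}$ or $\psi_{2,0}$, $f^1$ is a combination of gradients at $0$, and $f^2$ is a combination of second differences in the ball. Written in $(j+1)$-letters, $f^i$ has coefficients of total size at most $(2r)^iL^{-1/2-i}$.

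In a word with two letters, $1-\Loc$ removes the terms of total order $0$ and $1$. In a word with four letters, the term of order $0$ vanishes by anticommutativity. Longer words are covered by~\eqref{eq:resc}. In every case the gain for $(1-\Loc)F$ is at most $C_*r^8L^{-3}$, and the number of squares costs $L^2$.

It remains to move $\Loc F$ from $r'$ to $9$. For $r\le L/2$ we already have $r'=9$. The terms with $r>L/2$ contribute at most $C_*L^2e^{-L/4}\|V\|_{j,h}$.

(b) By locality and Lemma~\ref{lem:step}, the small balls that meet no ghost column give the second term. Balls that are not small have $r>L$, and contribute at most $C_*L^2e^{-L/2}\|V_j\|_{j,h}$.

Suppose now that a small ball meets the column $x=0$; the other end is symmetric. Since $\psi_1$ vanishes on that column, every $\psi_{1,z'}$ in the ball is a signed sum of at most $2r\ell_j$ first differences in the ball. The same is true of $\psi_{2,z'}-\psi_{2,z}$. Hence each letter is $0$ or $\ell_j^{1/2}\psi_{2,z}$, plus a remainder of size at most $2rL^{-3/2}$ in $(j+1)$-letters. As $\psi_{2,z}^2=0$, a word with two letters gains $C_*r^2L^{-2}$. Longer words gain $C_*L^{-2}$ by~\eqref{eq:resc}. Within a square on scale $j+1$, the centers of such balls are covered by $2rL$ squares on scale $j$. The total factor is therefore $C_*L^{-1}$.
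\end{proof}

Now fix $L$ so large that $C_*/L\le\frac14L^{-\theta}$ for the constants of both lemmas. Then fix $h=6\gamma(L)$, and write $\|\cdot\|_j=\|\cdot\|_{j,h}$.

\section{Determination of the critical point}\label{sec:tune}

In this section all potentials live on $\mathbb Z^2$, and I omit the superscript $\infty$. There are nine directions which do not contract, and nine parameters $\bu$. The first task is to check that
\[
\mathsf A=\partial_\bu\Pi V_0\big|_{\bu=\bu_0,\,m=\lambda=0}
\]
is invertible.

The action~\eqref{eq:A} is affine in each $t_e$, and $\partial_{t_e}\mathcal A$ is a product of two linear forms. Hence $\mathcal W(\sigma_e)=t_e+(1-t_e^2)\partial_{t_e}\mathcal A$. It follows that all first derivatives of $V_0$ in $(\bu,m)$ at this point are quadratic in the fields.

On constant fields the summand of~\eqref{eq:A} is $[2-(1+t_{1,z})(1+t_{2,z})]\bar\xi\bar\eta$, and $\bar\xi\bar\eta=\phi_2\phi_1/(1-t_2)$. Therefore $\partial_m\nu=-1$ and $\partial_\beta\nu=-\tau_0$, where
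\[
\tau_0=\frac{J_1(1-t_1^2)(1+t_2)+J_2(1-t_2^2)(1+t_1)}{1-t_2}>0 .
\]
The derivatives of $\nu$ in $g,v,w,d$ vanish. The parameter $d_i$ moves exactly the antisymmetric part of $\nu_i$. Regard the symmetric parts as quadratic forms in commuting variables $X_1,X_2$. For $\mathcal L_{v,w,0}$ they are $X_1X_2$ and $\frac v2(X_1^2-X_2^2)+wX_1X_2$. With $\dot v=v-v_0$, their first order terms in Equation~\eqref{eq:V} at $\beta=\beta_0$ are thus
\begin{gather*}
g_{21}X_1^2+(g_{11}+g_{22})X_1X_2+g_{12}X_2^2,\\
(v_0g_{11}-\tfrac{\dot v}2)X_1^2+(v_0g_{12}-v_0g_{21}-w)X_1X_2-(v_0g_{22}-\tfrac{\dot v}2)X_2^2 .
\end{gather*}
Both vanish only if $g=0$ and $\dot v=w=0$. So $\mathsf A$ is invertible.

\begin{lemma}\label{lem:tune}
There is $\varepsilon_1>0$ such that, for small $|\lambda|$, there are real $(\beta_c,g,v,w,d)=\bu_0+O(\lambda)$ and $\tau=\tau_0+O(\lambda)$ with the following property. If $\beta=\beta_c+\delta$ and $m=-\tau\delta$, with $\delta\in\mathbb C$ and $|\delta|\ell_j\le\varepsilon_1$, then
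\begin{equation}
\|V_j\|_j\le C(|\lambda|+|\delta|\ell_j)\,\ell_j^{-\theta}.\label{eq:bulk}
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: $\delta=0$.} Let $m=0$, and let $\varepsilon\ge|\lambda|$ be small. Consider real data $(\bu,Y_0,Y_1,\dots)$, with $Y_j$ in the range of $\Pi$, such that
\[
|\bu-\bu_0|\le\varepsilon,\qquad\|Y_j\|_j\le\varepsilon\ell_j^{-\theta}.
\]
They form a convex set which is compact in the product topology. Define $W_0=(1-\Pi)V_0(\bu)$ and
\[
W_{j+1}=(1-\Pi)\cR_j(Y_j+W_j),\qquad D_j=\Pi\cR_j(Y_j+W_j)-Y_j .
\]
Lemmas~\ref{lem:step} and~\ref{lem:contr}(a) give $\|W_j\|_j\le C\varepsilon\ell_j^{-\theta}$ by induction. The part of degree at least four is smaller. It satisfies $\|W_0^{\ge4}\|_0\le C(|\lambda|+\varepsilon^2)$ and
\[
\|W_{j+1}^{\ge4}\|_{j+1}\le\tfrac14L^{-\theta}\|W_j^{\ge4}\|_j+C\varepsilon^2\ell_j^{-2\theta},
\]
so its norm is at most $C(|\lambda|+\varepsilon^2)\ell_j^{-\theta}$. By Equation~\eqref{eq:TPi} the linear part of $D_j$ is $\Pi T_jW_j^{\ge4}$, so $\|D_j\|_{j+1}$ obeys the same bound. Now set
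\[
Y_j'=-\sum_{i\ge j}D_i,\qquad\bu'=\bu+\mathsf A^{-1}\bigl(Y_0'-\Pi V_0(\bu)\bigr).
\]
Using~\eqref{eq:locnorm}, both $\ell_j^\theta\|Y_j'\|_j$ and $|\bu'-\bu_0|$ are at most $C(|\lambda|+\varepsilon^2)$. With $\varepsilon=2C|\lambda|$ the set is mapped into itself.

Each component $W_j(r)$ is given by finitely many operations, continuous in $\bu,Y_0,\dots,Y_{j-1}$, apart from the sums over $r$ in $\Pi$. These sums converge uniformly, as do the sums over $i$. So the map is continuous, and the Schauder--Tychonoff theorem gives a fixed point. There $V_j^c:=Y_j+W_j$ is the flow started from $V_0(\bu)$, and $\|V_j^c\|_j\le C|\lambda|\ell_j^{-\theta}$. This defines $\beta_c,g,v,w,d$.

\emph{Step 2: the linear flow.} From now on $T_j$ is taken at $m=0$. Let $T_{j,i}=T_{j-1}\cdots T_i$, and let $W$ be a potential on scale $i$. By Equation~\eqref{eq:TPi} and Lemma~\ref{lem:contr}(a),
\[
\|(1-\Pi)T_{j,i}W\|_j\le C(\ell_i/\ell_j)^\theta\|W\|_i,
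\]
and the increments of $\Pi T_{j,i}W$ obey the same bound. Hence the coefficients $\nu_1,\nu_2$ stay bounded, and $\nu$ converges to a limit $\nu_\infty(W)$. If $\mathsf m$ is the local potential $\psi_2\psi_1$, then
\begin{equation}
\ell_i|\nu_\infty(W)|+\|T_{j,i}W-\nu_\infty(W)\mathsf m\|_j\le C\|W\|_i .\label{eq:lin}
\end{equation}
In particular $\|T_{j,i}\|\le C\ell_j/\ell_i$. For quadratic $W$ we have $\nu_\infty(W)=\nu(W)$.

\emph{Step 3: first order in $\delta$.} By Lemmas~\ref{lem:gram} and~\ref{lem:step}, $\cR_jV$ is analytic in $(V,m)$ for $\|V\|_j<\varepsilon_L$ and $|m|\ell_j<1$, and is bounded by $C\|V\|_j$. Differentiate the flow at $V^c$ in a direction $(\dot\beta,\dot m)$ of bounded size. Cauchy's estimates give
\[
\dot V_{j+1}=T_j\dot V_j+f_j,\qquad\|f_j\|_{j+1}\le C|\lambda|\ell_j^{-\theta}(\|\dot V_j\|_j+\ell_j).
\]
From $\dot V_j=T_{j,0}\dot V_0+\sum_{i<j}T_{j,i+1}f_i$ and Gronwall's inequality, $\|\dot V_j\|_j\le C\ell_j$. Hence $\|f_j\|_{j+1}\le C|\lambda|\ell_j^{1-\theta}$. By~\eqref{eq:lin},
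\[
\|\dot V_j-\mathcal N\mathsf m\|_j\le C\ell_j^{1-\theta},\qquad\mathcal N:=\nu_\infty(\dot V_0)+\sum_{i\ge0}\nu_\infty(f_i).
\]
The real linear form $\mathcal N(\dot\beta,\dot m)$ differs from $-\tau_0\dot\beta-\dot m$ by $O(\lambda)$. Define $\tau$ by $\mathcal N(1,-\tau)=0$. In this direction $\|\dot V_j\|_j\le C\ell_j^{1-\theta}$.

\emph{Step 4: the remainder.} Let $\tilde V_j=V_j-V_j^c-\delta\dot V_j$, so that $\|\tilde V_0\|_0\le C|\delta|^2$. Suppose that $\|\tilde V_i\|_i\le C'|\delta|^2\ell_i^{2-\theta}$ for $i<j$, with $C'\varepsilon_1\le1$. Then $\|V_i-V_i^c\|_i\le C|\delta|\ell_i^{1-\theta}$, with $C$ independent of $C'$. For small $\varepsilon_1$, Taylor's formula and Cauchy's estimates give
\[
\|\tilde V_{i+1}-T_i\tilde V_i\|_{i+1}\le C|\lambda|\|\tilde V_i\|_i+C|\delta|^2\ell_i^{2-\theta}.
\]
Multiply by $C\ell_j/\ell_{i+1}$ and sum over $i<j$. Since $\theta<1$, this gives $\|\tilde V_j\|_j\le C(1+|\lambda|C')|\delta|^2\ell_j^{2-\theta}$. The induction closes with $C'=2C$ and small $\lambda$, which proves~\eqref{eq:bulk}.
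\end{proof}

\section{Calculation of the partition function}\label{sec:Z}

Return to the cylinder, with the parameters of Lemma~\ref{lem:tune}. Decrease $\varepsilon_1$ and $\lambda_0$ if necessary; in particular take $\varepsilon_1\le\frac14$ and $\tau\varepsilon_1\le\frac12$. Lemmas~\ref{lem:step} and~\ref{lem:contr}(b) give
\[
\|V_{j+1}\|_{j+1}\le\tfrac14L^{-\theta}\|V_j\|_j+C\|V_j^\infty\|_j+C\|V_j\|_j^2 .
\]
By induction,
\begin{equation}
\|V_j\|_j+\|\varphi_j\|_j\le C(|\lambda|+\varepsilon_1)\ell_j^{-\theta}\label{eq:flow}
\end{equation}
whenever $|\delta|\ell_j\le\varepsilon_1$ and $4\ell_j\le\min(M,N)$. No boundary parameter has to be adjusted.

If $r\ell_j\le\min(M,N)/4$, locality gives the exact identity
\[
\sum_z\varphi_j(z,r)=MN\varphi_j^\infty(r)+Ns_j(r),
\]
where $s_j(r)$ does not depend on $M$ or $N$. It is the sum of $\varphi_j(z,r)-\varphi_j^\infty(r)$ over the $2r\ell_j$ sites of one row that are nearest the ends. Evaluating it on a large cylinder, and using~\eqref{eq:flow} and translation invariance in $y$, we get
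\[
|\varphi_j^\infty(r)|\le Ce^{-r}\ell_j^{-2-\theta},\qquad|s_j(r)|\le Cre^{-r}\ell_j^{-1-\theta}.
\]
Put $p_j=\sum_r\varphi_j^\infty(r)$ and $s_j=\sum_rs_j(r)$. Only balls that are not small contribute to the left side of
\begin{equation}
\Bigl|\sum_{z,r}\varphi_j(z,r)-p_jMN-s_jN\Bigr|\le CMN\ell_j^{-2-\theta}e^{-\min(M,N)/8\ell_j}.\label{eq:vac}
\end{equation}
Define, independently of $M$ and $N$,
\[
\hat p(\delta)=a_0+\sum_{j:\,|\delta|\ell_j\le\varepsilon_1}p_j,\qquad\hat s(\delta)=a_1+\sum_{j:\,|\delta|\ell_j\le\varepsilon_1}s_j .
\]

\begin{lemma}\label{lem:comp}
Let $K\ge1$ and $\delta\in\mathbb R$. Suppose that a number $\ell\le\min(M,N)$ satisfies $|\delta|\ell\le K$ and $\|S^{-1}\|\le K\ell$, and is large enough depending on $K$. Then
\[
\log Z=\tfrac12\log\det S+\hat p(\delta)MN+\hat s(\delta)N+O_K(MN\ell^{-2-\theta}).
\]
\end{lemma}

\begin{proof}
Let $j_1$ be the largest integer with $\ell_{j_1}\le\varepsilon_1\ell/K$. By Lemma~\ref{lem:gram}(b), for $j\ge j_1$ the covariances $\Gamma_j$ and $\sum_{i\ge j}\Gamma_i$ have Gram constant $\gamma_KL^{-(j-j_1)}$ on scale $j$. Choose $n=n(K)$ with $2^nh\ge6\gamma_K$, and put $j_0=j_1-n$.

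Up to scale $j_0$ use~\eqref{eq:flow}. In each of the next $n$ steps, double the parameter $h$. Lemma~\ref{lem:step} allows this because $L\ge145$, and each step multiplies the norm by a bounded factor. Thus $\|V_{j_1}\|_{j_1,2^nh}\le C_K\ell^{-\theta}$, which is small for large $\ell$. In every later step, divide $h$ by $L$. The hypothesis of Lemma~\ref{lem:step} continues to hold, and the norm is multiplied by at most $C_*/L+C_K\ell^{-\theta}\le\frac12$.

For $j\ge j_0$ the cylinder is covered by $C_KMN/\ell^2$ squares of side $\ell_j$. Hence
\[
\sum_{j>j_0}\sum_{z,r}|\varphi_j(z,r)|\le C_KMN\ell^{-2-\theta}.
\]
Once a single square covers the cylinder, the integral of $e^{V_j}$ with covariance $\sum_{i\ge j}\Gamma_i$ differs from $1$ by at most $e^{\|V_j\|}-1$, which tends to zero. So the integral in Equation~\eqref{eq:Z} equals $\pm\Pf S\cdot\exp\sum_{j,z,r}\varphi_j(z,r)$, and the exponent is real.

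The errors~\eqref{eq:vac} for $j\le j_0$ sum to $O(MN\ell^{-2-\theta})$. The terms with $j>j_0$ in $\hat pMN+\hat sN$ are $O_K(MN\ell^{-2-\theta})$, and so is $M\log(1+t_2^N)$.
\end{proof}

\section{Universal finite size corrections}\label{sec:uni}

Let $\ell=\min(M,N)$ and $|\delta|\ell\le K$, and allow constants to depend on $K$. By~\eqref{eq:gap}, Lemma~\ref{lem:comp} applies with a larger $K$. It remains to expand $\det S$.

By Equation~\eqref{eq:Sk}, $\det S(k)=\det(a^2+B^*B)$. As a function of $M$, this tridiagonal determinant satisfies
\[
\mathcal D_{M+1}=(a^2+b^2+|c|^2)\mathcal D_M-b^2|c|^2\mathcal D_{M-1},\qquad\mathcal D_0=1,\quad\mathcal D_1=a^2+b^2 .
\]
Define $\Omega\ge0$, $\Delta$ and $A_\pm$ by
\begin{gather*}
2b|c|\cosh\Omega=a^2+b^2+|c|^2,\qquad\Delta=2b|c|\sinh\Omega,\\
A_\pm=\frac{\Delta\pm(a^2+b^2-|c|^2)}{2\Delta}.
\end{gather*}
Then $\mathcal D_M=(b|c|)^M(A_+e^{M\Omega}+A_-e^{-M\Omega})$. So $\log\det S(k)=F(k)+G(k)$, with
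\[
F=M\log(b|c|)+M\Omega+\log A_+,\qquad G=\log\Bigl(1+\frac{A_-}{A_+}e^{-2M\Omega}\Bigr).
\]
For small $m$ and $k$ away from $0$, both $\Omega$ and $A_+$ are smooth and bounded below, because $b-|c|$ is bounded below.

Near $m=k=0$ put $\omega=\sqrt{m^2+v^2k^2}$. Let $O_1$ denote functions whose derivatives of order $i$ in $(m,k)$ are $O(\omega^{1-i})$. The identity $2(\cosh\Omega-1)=[a^2+(b-|c|)^2]/(b|c|)$ shows that $\Omega^2$ is analytic, with leading part $\omega^2$. Also $a^2+b^2-|c|^2=2m+\omega O_1$. Consequently, for each sign of $m$,
\begin{equation}
\Omega=\omega(1+O_1),\qquad A_\pm=\frac{\omega\pm m}{2\omega}(1+O_1).\label{eq:sym}
\end{equation}
The second formula is immediate when $\pm m\ge0$. For the other sign it follows from $A_+A_-=a^2|c|^2/\Delta^2$. I will compare $F$ and $G$ with
\[
F^0=M\omega+\log\frac{\omega+m}{2\omega},\qquad G^0=\log\Bigl(1+\frac{\omega-m}{\omega+m}e^{-2M\omega}\Bigr),
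\]
which are defined for all real $k\neq0$. Sums of these two functions run over all of $\frac\pi N(2\mathbb Z+1)$.

Consider $G$ first. Momenta outside a fixed small neighborhood of $0$ contribute $O(Ne^{-M/C})$ to the sums of $G$ and of $G^0$. Inside it, Equation~\eqref{eq:sym} gives $|G-G^0|\le C(\omega+M\omega^2)$, with an extra factor $e^{-M\omega}$ when $|k|\ge|m|$. At most $CN|m|$ momenta have $|k|<|m|$, and $\sum_ke^{-M\omega/2}\le CN/M$. Hence
\begin{equation}
\sum_kG(k)=\sum_kG^0(k)+O(MN\ell^{-3}).\label{eq:G}
\end{equation}

For $F$, let $\mathcal E[f]=\sum_kf(k)-\frac N{2\pi}\int f\,dk$. If $f$ is smooth and either periodic or compactly supported, Poisson summation gives
\begin{equation}
|\mathcal E[f]|\le CN^{-3}\|f^{(4)}\|_{L^1}.\label{eq:poisson}
\end{equation}
Let $\chi$ be a smooth even cutoff, equal to $1$ near $0$ and supported where~\eqref{eq:sym} holds. Then $F-\chi F^0=M\log b+Mf_2+f_1$, where
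\[
|f_n^{(i)}(k)|\le C(\ell^{-1}+|k|)^n|k|^{-i},\qquad0<|k|\le\pi,\quad i\le4 .
\]
Estimate $\mathcal E[\chi(Nk)f_n]$ by absolute values, and the rest of $f_n$ by~\eqref{eq:poisson}. This gives $\mathcal E[f_n]=O(\ell^{-n})$, and therefore
\begin{equation}
\mathcal E[F]=\mathcal E[\chi F^0]+O(MN\ell^{-3}).\label{eq:F}
\end{equation}

By~\eqref{eq:poisson}, replacing $\chi(k)$ by $\chi(k/k_*)$ changes $\mathcal E[\chi F^0]$ by $O(MN^{-3})$, uniformly in $k_*\ge1$. Write $F^0=vM|k|-\log2+F^1$, where $\partial_k^iF^1=O(|k|^{-1-i})$ at infinity, and let $k_*\to\infty$. The constant contributes nothing in the limit. By the Euler--Maclaurin formula, $vM|k|$ contributes $\pi vM/(6N)$. By dominated convergence, $F^1$ contributes the absolutely convergent sum of its midpoint-rule errors on the intervals $\frac{2\pi}N[n-1,n]$. On each of these intervals $F^0-F^1$ is affine, so $F^0$ has the same errors. Substituting $k=2\pi u/N$ and comparing with Equation~\eqref{eq:kappa},
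\[
\tfrac12\mathcal E[\chi F^0]+\tfrac12\sum_kG^0(k)=\kappa(vM/N,mM)+O(MN^{-3}).
\]
Together with Equations~\eqref{eq:G} and~\eqref{eq:F} and Lemma~\ref{lem:comp}, this proves Theorem~\ref{thm}(a), with
\begin{align*}
p(\beta)&=\hat p(\delta)+\frac1{4\pi}\int_{-\pi}^\pi\bigl[\log(b|c|)+\Omega\bigr]dk,\\
s(\beta)&=\hat s(\delta)+\frac1{4\pi}\int_{-\pi}^\pi\log A_+\,dk .
\end{align*}

For part (b) take $\delta<0$, so that $m>0$. By~\eqref{eq:gap}, Lemma~\ref{lem:comp} applies with $\ell=1/m$ for all large $M$ and $N$. Hence $p_\infty(\beta)=p(\beta)+O(|\delta|^{2+\theta})$. Each $p_j$ is analytic in $|\delta|<\varepsilon_1/\ell_j$ and bounded there by $C\ell_j^{-2-\theta}$. It therefore differs from its first order Taylor polynomial by $O(\delta^2\ell_j^{-\theta})$, which is summable in $j$. The Taylor polynomials with $|\delta|\ell_j>\varepsilon_1$ sum to $O(|\delta|^{2+\theta})$. So $\hat p$ is affine up to $O(\delta^2)$. By~\eqref{eq:sym}, the second $m$-derivative of the integral term in $p(\beta)$ is
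\[
\frac1{4\pi}\int\chi(k)\frac{v^2k^2}{\omega^3}\,dk+O(1)=\frac1{2\pi v}\log\frac1m+O(1).
\]
Integrating twice completes the proof of Theorem~\ref{thm}.

Finally, consider the limiting geometries. At $\mu=0$ the $n$th term of Equation~\eqref{eq:kappa} is $\log(1+q^{2n-1})$, and the product formulas for the theta functions give Equation~\eqref{eq:theta}. Thus $\kappa(\zeta,0)=\pi\zeta/12+o(1)$ as $\zeta\to\infty$, which gives Equation~\eqref{eq:cyl}.

As $\zeta\to0$ with $\mu$ fixed, the midpoint-rule errors of $F^0$ are $O(n^{-2})$ uniformly in $\zeta$. The sum of $G^0$ is a Riemann sum, so
\[
\lim_{\zeta\to0}\zeta\,\kappa(\zeta,\mu)=\Theta(\mu):=\frac1{2\pi}\int_0^\infty\log\Bigl(1+\frac{E-\mu}{E+\mu}e^{-2E}\Bigr)dt,\qquad E=\sqrt{\mu^2+t^2}.
\]
Throughout the critical window, the pressure per unit length of the open strip is therefore
\[
p(\beta)M+s(\beta)+\frac{\Theta(\tau(\beta_c-\beta)M)}{vM}+O(M^{-1-\theta}),
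\]
with the scaling function known from the nearest-neighbor model \cite{ES}. Since $\Theta(0)=\pi/48$, this includes Equation~\eqref{eq:strip}.

\end{document}
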